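\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Conv}{Conv}

\begin{document}

\title{Non-algebraic hypersurfaces from combinatorial patchworking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the convexity hypothesis in Viro's combinatorial patchworking theorem cannot be removed. For every $d\ge 3$ and every $n\ge C\log\log d$, some primitive triangulation patchworks a hypersurface of degree $d$ in $\RP^n$ which is not homotopy equivalent to any nonsingular real algebraic hypersurface of that degree.

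There are three steps. We replace the hypersurface by a skeleton assembled from the simplices of the triangulation. Using triangulations suggested by non-projective quotients on the toric side, we make a piece of the real skeleton equivalent to a suspension of any given subcomplex of a cube. The resulting torsion in homology takes more values than the complement of the discriminant has components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A hypersurface in real projective space can be given by a polynomial, or it can be drawn. To draw one, triangulate the Newton simplex, put a sign at each vertex, reflect the picture into every orthant, and separate the plus signs from the minus signs. The result is called a \emph{T-hypersurface}. Viro's theorem \cite{V, GKZ} says that the drawing is isotopic to the zero set of a polynomial of the same degree, provided that the triangulation is \emph{convex}: its simplices are the domains of linearity of a convex function.

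The drawing makes sense for any triangulation, and whether convexity is really needed has been asked since the 1990s \cite{DW, IS2}. The usual way to show that a hypersurface is not algebraic is to find a restriction which it violates. Here that approach has produced evidence in the other direction. Non-convex T-hypersurfaces obey the classical inequalities and congruences \cite{IS2}, and the primitive ones obey the finer bounds by Hodge numbers \cite{RS, BLR}.

We take a different route, which has a parallel in the work of Gammage and Shende on mirror symmetry \cite{GS}. They use patchworking to retract a hypersurface in a complex torus onto an explicit skeleton, with one piece for each simplex. They then compute with the skeleton by matching its pieces with those of a toric variety. In this dictionary, convexity of the triangulation is quasi-projectivity of the toric variety, and the skeleton itself is defined whether or not it holds. Non-projective toric varieties far outnumber projective ones, so one is led to hope for the following.

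\begin{enumerate}
\item \label{it:survive} Homology of the real points of the skeleton, if it is not carried by the coordinate hyperplanes, survives in the T-hypersurface.
\item \label{it:flex} Without convexity, this homology can be prescribed almost at will, even in degree three.
\item \label{it:count} Algebraic hypersurfaces have too few topological types to keep up.
\end{enumerate}

We prove all three statements and conclude:

\begin{theorem}\label{thm:main}
There are constants $C,\eta>0$ with the following property. Fix
\begin{itemize}
\item a degree $d\ge 3$;
\item a dimension $n\ge C\log\log d$.
\end{itemize}
Then there is a primitive T-hypersurface $\cH\subset\RP^n$ of degree $d$ whose integral homology differs from that of the real locus of every nonsingular real algebraic hypersurface in $\RP^n$ of degree at most $d+\eta(d+n)$.
\end{theorem}

In particular $\cH$ is not isotopic, or even homotopy equivalent, to an algebraic hypersurface of degree $d$. Already for cubics, raising the degree to $\eta n$ does not help.

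Statement (\ref{it:survive}) is proved in Section \ref{sec:skeleton}. On real points the passage to the skeleton is elementary, so we use none of the symplectic geometry of \cite{GS}. Statement (\ref{it:flex}) is the main work. In Section \ref{sec:slices} we attach a triangulation of a certain polytope of cubic monomials to every subcomplex of a cube, and in Section \ref{sec:patch} we extend many such triangulations at once to a primitive triangulation of the Newton simplex. Statement (\ref{it:count}) follows from Milnor's bound on Betti numbers.

The theorem concerns high dimensions. It leaves the question open for plane curves; Section \ref{sec:limits} describes its limits. The next section motivates the construction and derives Theorem \ref{thm:main} from the results of the later ones.

\section{Our approach to the convexity problem}

\subsection{A nodal quartic}

This subsection is only motivation. The function $f=\sum_{i=1}^m (x_i^2-1)^2$ on $\RR^m$ has a critical point at the center of each face of the cube $[-1,1]^m$. Both its index and its critical value equal the dimension of the face. The quartic $\{f=k\}$ therefore has a node for each $k$-dimensional face, and each node has two real smoothings. After smoothing, the region $\{f\le k\}$ retracts onto the $(k-1)$-skeleton of the cube together with some of the $k$-faces, and the choice at a node decides whether its face is present.

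For $k$ near $m/3$ there are exponentially many nodes, but a quartic has only $O(m^4)$ coefficients. Most combinations of smoothings cannot be algebraic. The choices in patchworking are local, like the choices at the nodes, and our task is to reproduce this example with a primitive triangulation.

\subsection{T-hypersurfaces}

We work in homogeneous coordinates, with Newton simplex
\[
\Delta=\Big\{x\in\RR_{\ge0}^{n+1} : \sum x_i=d\Big\}.
\]
It contains $N_d=\binom{n+d}{n}$ lattice points. A lattice simplex is \emph{unimodular} if its edge vectors at a vertex form a basis of the integer vectors parallel to it. A triangulation is \emph{primitive} if all its simplices are unimodular. A primitive triangulation of $\Delta$ has $d^n$ simplices of dimension $n$.

Let $T$ be a lattice triangulation of $\Delta$ and $\eps$ a function from its vertices to $\{\pm1\}$. The reflections $\theta\in\{\pm1\}^{n+1}$ carry $T$ to a triangulation of the sphere $\{\sum|x_i|=d\}$. Let $s$ be the function on this sphere which is affine on each simplex and takes the value $\eps(a)\theta^a$ at the reflected vertex $\theta a$. Then $s(-x)=(-1)^ds(x)$.

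\begin{definition}
The \emph{T-hypersurface} $\cH(T,\eps)\subset\RP^n$ is the quotient of $\{s=0\}$ by the antipodal map. It has \emph{degree} $d$, and is \emph{primitive} if $T$ is.
\end{definition}

Homology always has integer coefficients unless a field is indicated.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use four statements, proved later. The first combines (\ref{it:survive}) and (\ref{it:flex}).

\begin{quote}
\textbf{Let $n+1=13m+2r$ with $m\ge1$ and $r\ge0$, and put $M=5m+r$ and $k=\lceil N_d/(n+1)^{11}\rceil$. For any subcomplexes $K_1,\dots,K_k$ of the cube $[0,1]^m$, there is a primitive T-hypersurface $\cH$ of degree $d$ such that $\bigoplus_i H_1(K_i)$ embeds in $H_M(\cH)$ (Theorem \ref{thm:realize}).}
\end{quote}

The embedding passes through a part $L$ of the real skeleton and a subcomplex $L_\partial\subset L$:
\[
\bigoplus_i H_1(K_i)\;\cong\;H_M(L,L_\partial)\;\xleftarrow{\ \sim\ }\;H_M(L)\;\hookrightarrow\;H_M(\cH).
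\]
The second statement supplies the complexes.

\begin{quote}
\textbf{There is an integer $C_0$ such that, for $\ell\ge1$ and $2\le p<2^{2^\ell}$, the cube $[0,1]^{C_0\ell}$ has a subcomplex with first homology $\ZZ/p$ (Proposition \ref{prop:moore}).}
\end{quote}

The last two are upper bounds.

\begin{quote}
\textbf{At most $\beta=(8d)^n$ primes divide the order of the torsion in a homology group of a primitive T-hypersurface of degree $d$ (Lemma \ref{lem:primes}).}

\smallskip
\textbf{Nonsingular real hypersurfaces of degree at most $D$ in $\RP^n$ have at most $(4D)^{3nN_D}$ topological types of real locus (Lemma \ref{lem:algebraic}).}
\end{quote}

Put $c=1/(14C_0)$. By choosing $C$ large, we may assume that $n$ exceeds any fixed constant and that
\begin{equation}\label{eq:hyp}
\log_2(8d)\le 2^{cn/4}.
\end{equation}
Let $m$ be the largest integer with $13m\le n+1$ and $m\equiv n+1 \pmod 2$, so that $n+1=13m+2r$ for some $r\geq0$. Let $\ell=\lfloor m/C_0\rfloor$. Then $\ell\ge cn$.

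The number $\Pi$ of primes below $2^{2^\ell}$ is at least $2^{2^{\ell-1}}$. By \eqref{eq:hyp} we have $\log_2\beta\le 2^{\ell-2}$, so $k\le\beta\le\Pi$ and $\log_2(\Pi/\beta)\ge 2^{cn-2}$.

For each set $S$ of $k$ such primes, the first two statements give a primitive T-hypersurface $\cH_S$ such that $H_M(\cH_S)$ has an element of order $p$ for every $p\in S$. By the third, a given group arises from at most $\binom{\beta}{k}$ sets $S$. The groups $H_M(\cH_S)$ thus fall into at least $\binom{\Pi}{k}/\binom{\beta}{k}\ge(\Pi/\beta)^k$ isomorphism classes. The binary logarithm of this number is at least
\begin{equation}\label{eq:lower}
\frac{2^{cn-2}}{(n+1)^{11}}\,N_d .
\end{equation}

Now choose $0<\eta\le1$ so small that $\int_0^1\log_2(1+2\eta/u)\,du\le c/4$, and let $D=\lfloor d+\eta(d+n)\rfloor$. The integrand is decreasing, so
\[
\frac{N_D}{N_d}=\prod_{i=1}^n\frac{D+i}{d+i}\le\prod_{i=1}^n\Big(1+\frac{2\eta n}{i}\Big)\le 2^{cn/4}.
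\]
Also $D\le 2dn$, so $\log_2(4D)\le 2\cdot2^{cn/4}$ by \eqref{eq:hyp}. By the fourth statement, the binary logarithm of the number of algebraic types of degree at most $D$ is at most
\[
3nN_D\log_2(4D)\le 6n\,2^{cn/2}N_d .
\]
For large $n$ this is smaller than \eqref{eq:lower}. Some $H_M(\cH_S)$ is therefore not the $M$-th homology of any of these algebraic hypersurfaces. \qed

\subsection{Related work}

For curves, the role of convexity was studied by De Loera and Wicklin \cite{DW}. Itenberg and Shustin showed that non-convex patchworking gives real pseudo-holomorphic curves \cite{IS1}, and they treated all dimensions in \cite{IS2}. Brugall\'e, L\'opez de Medrano and Rau \cite{BLR} extended the Betti number bounds of Renaudineau and Shaw \cite{RS} to non-convex primitive triangulations.

The closest negative results we know concern structures finer than the topology of the hypersurface. Bertrand and Brugall\'e, having shown that convexity is unnecessary for trigonal curves \cite{BB1}, used the general (non-combinatorial) form of patchworking to build curves in ruled surfaces whose position relative to the ruling is not algebraic \cite{BB2}. Celaya, Loho and Yuen \cite{CLY} obtained a non-realizable oriented matroid from a triangulation of a product of simplices. As far as we know, no T-hypersurface in $\RP^n$ was previously known to have a non-algebraic isotopy type.

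Several of our tools are borrowed. The skeleton comes from \cite{FLTZ, RSTZ, GS, Z}. The comparison of counts follows the proof, by Goodman and Pollack \cite{GP} and Kalai \cite{K}, that most triangulated spheres are not polytopal; Kalai's spheres are also indexed by order ideals. Our triangulations are modeled on the quotients of Bia{\l}ynicki-Birula and Sommese \cite{BS} and on Morelli's cobordisms \cite{Mo}. Using torsion to distinguish doubly exponentially many homotopy types is an idea of Newman \cite{N1, N2}. Placing, pulling and unimodular dicings are standard \cite{DRS, HPPS}.

\section{The real skeleton}\label{sec:skeleton}

\subsection{Definition}

For a simplex $\sigma$ of $T$, let
\[
G_\sigma=\{\theta\in(S^1)^{n+1} : \eps(a)\theta^a=-1\text{ for every vertex $a$ of }\sigma\},
\]
and let
\[
\Lambda=\bigcup_{\sigma\in T}G_\sigma\times\sigma\;\subset\;(S^1)^{n+1}\times\Delta.
\]
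When $\eps\equiv-1$, this is, up to a sign convention, the boundary of the Fang--Liu--Treumann--Zaslow Lagrangian of the stacky fan over $T$. It is the space which appears in \cite{GS, Z} as the skeleton of a very affine hypersurface. Other choices of $\eps$ translate the groups $G_\sigma$. The definition does not involve convexity.

The real points of $\Lambda$ are those with $\theta\in\{\pm1\}^{n+1}$, one fiber for each orthant. We need only one of these fibers.

\begin{definition}
Let $L=L(T,\eps)$ be the fiber of $\Lambda$ over $\theta=1$. It is the subcomplex of $T$ formed by the simplices all of whose vertices are negative.
\end{definition}

\subsection{From the skeleton to the hypersurface}

The next lemma lets us ignore the other orthants.

\begin{lemma}\label{lem:survive}
Let $q\ge1$. If $H_q(L)\to H_q(L,L\cap\partial\Delta)$ is injective, then $H_q(L)$ embeds in $H_q(\cH(T,\eps))$.
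\end{lemma}

\begin{proof}
Write $\cH=\cH(T,\eps)$. The simplex $\Delta$ embeds in $\RP^n$, and its interior $\Delta^\circ$ is open there. Let $\Delta_-$ and $\Delta_+$ be the parts of $\Delta$ where $s\le0$ and $s\ge0$. Their intersection is $\cH_0=\cH\cap\Delta$. As $\Delta$ is contractible, the Mayer--Vietoris sequence gives
\[
H_q(\cH_0)\cong H_q(\Delta_-)\oplus H_q(\Delta_+).
\]
Let $j:H_q(L)\to H_q(\cH_0)$ send $z$ to the class corresponding to $(z,0)$.

Define a retraction $\rho:\Delta_-\to L$ by deleting the barycentric coordinates at positive vertices and renormalizing. The point $\rho(x)$ lies in every simplex that contains $x$, so $\rho$ carries $\Delta_-\cap\partial\Delta$ into $L\cap\partial\Delta$. Consider the composite
\begin{multline*}
H_q(L)\xrightarrow{\ j\ }H_q(\cH_0)\to H_q(\cH)\to H_q(\cH,\cH\setminus\Delta^\circ)\\
\cong H_q(\cH_0,\cH_0\cap\partial\Delta)\xrightarrow{\ \rho_*\ }H_q(L,L\cap\partial\Delta),
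\end{multline*}
where the isomorphism is excision. Since $\rho_*j$ is the identity of $H_q(L)$, the composite is the natural map. It is injective by hypothesis, and it factors through $H_q(\cH)$.
\end{proof}

\section{Slices}\label{sec:slices}

Throughout this section and the next, $n+1=13m+2r$ and $M=5m+r$, with $m\ge1$ and $r\ge0$.

\subsection{The pieces}

Take $m$ disjoint cycles of length four. Attach a pendant edge, ending in a new leaf, at each of their $4m$ vertices, and attach $r$ further pendant edges at any of these vertices. The result is a bipartite graph with $8m+r$ vertices. Call its two vertex classes $A$ and $B$, and note that the pendant edges cover all the vertices.

Let $Z=\{z_j : j\in\ZZ/M\}$. Since $|A|+|B|+|Z|=n+1$, we may index the coordinates of $\RR^{n+1}$ by $A\sqcup B\sqcup Z$. Write $\Delta_A,\Delta_B,\Delta_Z$ for the standard simplices on these blocks, and put
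\[
Q=\Delta_A\times\Delta_B\times\Delta_Z .
\]
The vertices of $Q$ are exponents of cubic monomials.

Identify an edge $ab$ of the graph with the vertex $e_a+e_b$ of $\Delta_A\times\Delta_B$. Divide the edges into $M$ sets: $V_1,\dots,V_m$ are the four-cycles, and $V_{m+1},\dots,V_M$ each consist of one pendant edge. The linear spans of the $V_j$ are independent, because each pendant edge has its own leaf and the cycles are disjoint.

For $j\le m$, the set $V_j$ is the vertex set of a square. Call one pair of opposite vertices $0,1$ and the other pair $*,\top$. Give $V_j$ the partial order
\[
0<*<\top,\qquad 1<*<\top .
\]
Its chains form the triangulation of the square by the diagonal from $*$ to $\top$. Thus for every $j$, the chains of $V_j$ triangulate $\Conv(V_j)$. The join $J$ of these $M$ triangulations is a triangulation of $\Conv(\bigcup_jV_j)$.

For $v\in V_j$, define two vertices of $Q$ by
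\[
v^+=v+e_{z_j},\qquad v^-=v+e_{z_{j+1}} .
\]
Let $P\subset Q$ be the convex hull of all the points $v^\pm$. We give $v^+$ the sign $+1$ and $v^-$ the sign $-1$.

\subsection{Triangulations from order ideals}

For a set $\sigma$ of points $v^\pm$, write $\sigma_j^\pm=\{v\in V_j : v^\pm\in\sigma\}$.

\begin{definition}
Let $I$ be an order ideal (a downward closed subset) of the product poset $V_1\times\dots\times V_M$. The \emph{slice} $T_I$ is the collection of sets $\sigma$ such that:
\begin{enumerate}
\item[(a)] for each $j$, the set $\sigma_j^-\cup\sigma_j^+$ is a chain, and $u\le v$ for all $u\in\sigma_j^-$ and $v\in\sigma_j^+$;
\item[(b)] if every $\sigma_j^-$ is nonempty, then $(\max\sigma_j^-)_j\in I$;
\item[(c)] if every $\sigma_j^+$ is nonempty, then $(\min\sigma_j^+)_j\notin I$.
\end{enumerate}
\end{definition}

Passing to a subset can only lower the maxima and raise the minima, so $T_I$ is a simplicial complex.

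\begin{proposition}\label{prop:slice}
For every order ideal $I$, the complex $T_I$ is a triangulation of $P$. Each of its simplices lies in $\tau\times\Delta_Z$ for some simplex $\tau$ of $J$.
\end{proposition}

\begin{proof}
The second claim follows from (a). For the first, we show that each $x\in P$ has exactly one expression
\[
x=\sum_v\,(y_v^+v^++y_v^-v^-),\qquad y_v^\pm\ge0,
\]
whose support lies in $T_I$.

Put $y_v=y_v^++y_v^-$. The projection of $x$ to $\Delta_A\times\Delta_B$ is $\sum y_vv$. By independence of the spans, the totals $\mu_j=\sum_{v\in V_j}y_v$ depend only on $x$, whatever the support. Condition (a) requires $y$ to be supported on a simplex of $J$, and this determines $y$.

Put $b_j=\sum_{v\in V_j}y_v^-$. The $z_j$-coordinate of $x$ is $\mu_j-b_j+b_{j-1}$. These equations determine the $b_j$ up to adding a common constant $\lambda$. The inequalities $0\le b_j\le\mu_j$ confine $\lambda$ to an interval $[\lambda_0,\lambda_1]$, which is nonempty because $x\in P$.

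For each $\lambda$ in this interval there is exactly one expression satisfying (a). In the chain of $V_j$ which supports $y$, the lowest $b_j$ units of mass go to the points $v^-$, and the rest to the points $v^+$. It remains to see that exactly one $\lambda$ satisfies (b) and (c).

At $\lambda_0$ some $b_j$ vanishes, so (b) holds vacuously. At $\lambda_1$ some $b_j$ equals $\mu_j$, so (c) holds vacuously. This settles the case $\lambda_0=\lambda_1$.

Suppose $\lambda_0<\lambda_1$. For all but finitely many $\lambda$, each $V_j$ has exactly one element $v_j(\lambda)$ whose mass is shared between the two signs. The tuple $v(\lambda)=(v_j(\lambda))_j$ is a nondecreasing step function of $\lambda$. For $\lambda>\lambda_0$, all the $b_j$ are positive, and (b) says that the left limit of $v$ at $\lambda$ is in $I$. For $\lambda<\lambda_1$, all the $\mu_j-b_j$ are positive, and (c) says that the right limit of $v$ at $\lambda$ is not in $I$.

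Since $I$ is an order ideal, $v$ lies in $I$ on an initial part of the interval and outside $I$ afterwards. Both conditions hold exactly at the point separating the two parts. That point is $\lambda_0$ if $v$ is never in $I$, and $\lambda_1$ if $v$ is always in $I$.
\end{proof}

\begin{remark}
This explains where the slices come from; it is not used below. The sets satisfying (a) alone form a join of $M$ complexes, of dimension one more than $P$. On the toric side this is a product of $M$ varieties, and $\lambda$ corresponds to an action of the multiplicative group with fixed components indexed by $\prod V_j$. Choosing an order ideal is choosing a quotient, as in \cite{BS}. Geometric invariant theory gives only the ideals defined by an inequality $\sum_j\omega_j(v_j)<0$.
\end{remark}

\subsection{The skeleton of a slice}

Let $L_I\subset T_I$ be the subcomplex spanned by the negative vertices. Its simplices are the tuples of chains $(\sigma_j^-)_j$ satisfying (b). Let $L_\partial\subset L_I$ consist of those for which some $\sigma_j^-$ is empty. This subcomplex does not depend on $I$.

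For $y_j\in\Conv(V_j)$, let $\operatorname{top}(y_j)$ be the largest element of the chain supporting $y_j$. Define a subcomplex of the product by
\[
|I|=\Big\{(y_j)\in\prod_j\Conv(V_j) : (\operatorname{top}(y_j))_j\in I\Big\}.
\]
The open cells of $|I|$ match the simplices of $L_I$ outside $L_\partial$: both are indexed by tuples of nonempty chains whose maxima lie in $I$. This gives the homology of the skeleton.

\begin{proposition}\label{prop:homology}
There are isomorphisms
\[
H_M(L_I)\xrightarrow{\ \sim\ }H_M(L_I,L_\partial)\cong H_1(|I|).
\]
Moreover, every point of $L_I\setminus L_\partial$ has all $n+1$ coordinates positive.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the standard simplex with $M$ vertices. The map
\[
\Sigma\times|I|\to L_I,\qquad(\mu,y)\mapsto\sum_j\mu_j\,(y_j+e_{z_{j+1}}),
\]
sends $\partial\Sigma\times|I|$ into $L_\partial$, and it restricts to a bijection between the complements. It induces a homeomorphism of the compact quotient spaces. Hence
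\begin{equation}\label{eq:shift}
H_q(L_I,L_\partial)\cong H_{q-M+1}(|I|)\quad\text{for all }q.
\end{equation}
Apply this first with $I$ the whole product poset. Then $|I|$ is a product of convex sets and $L_I$ is a join of convex sets, so both are contractible. It follows that the reduced homology of $L_\partial$ vanishes outside degree $M-2$. For arbitrary $I$, the long exact sequence of the pair now gives the first isomorphism, and \eqref{eq:shift} gives the second.

A point of $L_I\setminus L_\partial$ has $\mu_j>0$ for every $j$. Its $z_{j+1}$-coordinate is $\mu_j$. Each coordinate in $A\sqcup B$ is positive because it belongs to a pendant edge, which forms one of the sets $V_j$ by itself.
\end{proof}

\begin{lemma}\label{lem:cube}
For every subcomplex $K$ of $[0,1]^m$ there is an order ideal $I$ with $|I|$ homeomorphic to $K$.
\end{lemma}

\begin{proof}
For $j\le m$, the points of $\Conv(V_j)$ with $\operatorname{top}\neq\top$ form the path from $0$ through $*$ to $1$. Identify it with $[0,1]$. The function $\operatorname{top}$ takes the values $0$ and $1$ at the endpoints, and $*$ in the interior. So $\{0,1,*\}^m$ is the face poset of $[0,1]^m$, and it is an order ideal in $\prod_jV_j$, the remaining factors being points. Take for $I$ the set of faces of $K$.
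\end{proof}

\section{Patchworking the simplex}\label{sec:patch}

We now extend the slices, first from $P$ to $Q$ and then to $\Delta$, keeping every simplex unimodular.

\subsection{Placing}

\begin{lemma}\label{lem:placing}
Let $\mathcal P$ be a polytopal complex. Let $T$ be a geometric simplicial complex with convex support, each of whose simplices is spanned by vertices of a cell of $\mathcal P$. Then $T$ is a subcomplex of a triangulation which refines $\mathcal P$ and has no new vertices.
\end{lemma}

\begin{proof}
A cell $\Phi$ of $\mathcal P$ meets each simplex of $T$ in a face of that simplex. The simplices of $T$ lying in $\Phi$ therefore triangulate a convex polytope, possibly empty.

Order the vertices of $\mathcal P$ which are not in $T$, and add those lying in $\Phi$ one at a time, in this order. If $R$ is the polytope triangulated so far and $w$ is the next vertex, then $w\notin R$. We add the cones with apex $w$ over all simplices of $R$ visible from $w$, obtaining a triangulation of $\Conv(R\cup\{w\})$. In the end $\Phi$ is triangulated.

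This procedure commutes with restriction to a face $\Psi$ of $\Phi$. If $w\notin\Psi$, nothing is added in $\Psi$. If $w\in\Psi$, then the visibility from $w$ of a simplex in $\Psi$ is tested by segments inside $\Psi$. The triangulations of the cells therefore agree on common faces.
\end{proof}

\begin{proposition}\label{prop:Q}
Every slice $T_I$ is a subcomplex of a primitive triangulation of $Q$.
\end{proposition}

\begin{proof}
Every simplex spanned by vertices of a product of two standard simplices is unimodular, since the incidence matrix of a bipartite graph is totally unimodular. By Lemma \ref{lem:placing}, the complex $J$ extends to a triangulation $J'$ of $\Delta_A\times\Delta_B$ without new vertices, and $J'$ is primitive.

The polytopes $\tau\times\Delta_Z$, for $\tau\in J'$, and their faces subdivide $Q$. Each is lattice-isomorphic to a product of two standard simplices. By Proposition \ref{prop:slice}, Lemma \ref{lem:placing} applies to this subdivision and $T_I$. The triangulation it produces is primitive for the same reason as before.
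\end{proof}

\subsection{Dicing}

For a set $U$ of coordinates, write $x(U)=\sum_{i\in U}x_i$. Consider the functionals
\begin{equation}\label{eq:functionals}
x_i\quad(i\in A\sqcup B\sqcup Z),\qquad x(A),\qquad x(B),\qquad x(Z).
\end{equation}
Cut $\Delta$ along all hyperplanes on which one of them takes an integer value. Let $\cD$ be the resulting polytopal complex.

\begin{lemma}\label{lem:dicing}
The complex $\cD$ has the following properties.
\begin{enumerate}
\item Its vertices are lattice points.
\item If $w$ is a vertex of a cell and $\tau$ is a unimodular simplex in a face of that cell not containing $w$, then the cone with apex $w$ over $\tau$ is unimodular.
\item The endpoints of every edge differ by a vector $e_i-e_{i'}$.
\item If $t\in\ZZ_{\ge0}^{n+1}$ has coordinate sum $d-3$, then $t+Q$ is a cell.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) List the coordinates block by block. Each functional in \eqref{eq:functionals}, and also the total sum, is a sum of consecutive coordinates. Such a system is totally unimodular.

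(2) The face lies in a facet not containing $w$. Some functional in \eqref{eq:functionals} is a constant integer on that facet and is not constant on the cell. On the cell it ranges between two consecutive integers, so its value at $w$ differs by exactly one from its value on $\tau$. This gives the claim.

(3) The difference $u$ of the endpoints has entries in $\{0,\pm1\}$. It spans the common kernel of the total sum and of some of the functionals \eqref{eq:functionals}. If $u$ has nonzero entries $i,i'$ in the same block, then $e_i-e_{i'}$ lies in this kernel, so $u=\pm(e_i-e_{i'})$. Otherwise $u$ has at most three nonzero entries. They sum to zero, so there are exactly two.

(4) The polytope $t+Q$ is defined by $t_i\le x_i\le t_i+1$ for all $i$, together with $x(U)=t(U)+1$ for $U=A,B,Z$.
\end{proof}

\subsection{Prescribing homology}

\begin{theorem}\label{thm:realize}
Let $d\ge3$ and $k=\lceil N_d/(n+1)^{11}\rceil$, and let $K_1,\dots,K_k$ be subcomplexes of $[0,1]^m$. There is a primitive triangulation $T$ of $\Delta$, with signs $\eps$, such that
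\[
\bigoplus_{i=1}^kH_1(K_i)\;\cong\;H_M(L(T,\eps))\;\hookrightarrow\;H_M(\cH(T,\eps)).
\]
\end{theorem}

\begin{proof}
There are $N_{d-3}\ge N_d/(n+1)^3$ vectors $t\in\ZZ_{\ge0}^{n+1}$ with coordinate sum $d-3$. Two of them at $\ell^1$-distance at most $8$ differ by a sum of four vectors $e_i-e_{i'}$, allowing $i=i'$. Each is therefore within distance $8$ of at most $(n+1)^8$ of them. Choosing greedily, we find $t_1,\dots,t_k$ at pairwise distances greater than $8$.

Put $Q_i=t_i+Q$, and call the vertices of these cells \emph{marked}. Marked vertices of different $Q_i$ are at distance greater than $2$. By Lemma \ref{lem:dicing}(3), and because the edge graph of a polytope is connected, a cell of $\cD$ whose vertices are all marked is a face of a single $Q_i$.

Choose order ideals $I_i$ with $|I_i|\cong K_i$, by Lemma \ref{lem:cube}. By Proposition \ref{prop:Q}, each $Q_i$ has a primitive triangulation containing $t_i+T_{I_i}$.

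Order the unmarked vertices, and triangulate the cells $\Phi$ of $\cD$ by induction on dimension. If all vertices of $\Phi$ are marked, use the triangulation of the $Q_i$ containing it. Otherwise let $w$ be the first unmarked vertex of $\Phi$, and take the cone with apex $w$ over the triangulated faces of $\Phi$ not containing $w$. In any face containing $w$, this vertex is again the first unmarked one, so the construction is compatible with faces. We obtain a triangulation $T$ of $\Delta$, primitive by Lemma \ref{lem:dicing}(2).

Give the sign $-1$ to the vertices $t_i+v^-$, and $+1$ to all the others. By construction, a simplex of $T$ with only marked vertices lies in a single $Q_i$. If its vertices are negative, then it lies in the convex set $t_i+P$, and so belongs to the subcomplex $t_i+T_{I_i}$. Hence
\[
L=L(T,\eps)=\bigsqcup_i\,(t_i+L_{I_i}).
\]

Let $L'=\bigsqcup_i(t_i+L_\partial)$. Proposition \ref{prop:homology} shows that $L\cap\partial\Delta\subset L'$, and that
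\[
H_M(L)\xrightarrow{\ \sim\ }H_M(L,L')\cong\bigoplus_iH_1(K_i).
\]
The first map factors through $H_M(L,L\cap\partial\Delta)$, so Lemma \ref{lem:survive} applies.
\end{proof}

\section{Torsion and counting}

\subsection{Torsion in cubes}

The next proposition is a cubical analogue of the constructions in \cite{N1, N2}.

\begin{proposition}\label{prop:moore}
There is an integer $C_0$ such that, for all integers $\ell\ge1$ and $2\le p<2^{2^\ell}$, the cube $[0,1]^{C_0\ell}$ has a subcomplex $K$ with $H_1(K)\cong\ZZ/p$.
\end{proposition}

\begin{proof}
We first build a simplicial complex of bounded valence. Let $Y$ be a triangulated wedge of two circles, with classes $\alpha,\gamma\in H_1(Y)$. For $e\in\{0,1\}$, choose a piecewise linear self-map of $Y$ inducing
\[
\alpha\mapsto\alpha+e\gamma,\qquad\gamma\mapsto2\gamma.
\]
Fix a triangulation $W_e$ of its mapping cylinder, with collars added so that the two ends are disjoint full subcomplexes isomorphic to $Y$.

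Write $p$ in binary with $2^\ell$ digits, allowing leading zeros. Glue end to end the complexes $W_e$ given by the digits, starting from the most significant. The result deformation retracts onto its last copy of $Y$, and the class $\alpha$ of the first copy becomes $\alpha+p\gamma$. Cone off the circle $\alpha$ in the first copy and in the last copy, and call the result $X$. Then $H_1(X)\cong\ZZ/p$. For an absolute integer constant $C_1$, the complex $X$ has at most $2^{C_1\ell}$ vertices, each with at most $C_1$ neighbors.

Color the vertices of $X$ with $C_1^2+1$ colors so that distinct vertices at distance at most two have different colors. Put $h=C_1\ell$. Since $\binom{2h}{h}\ge2^h$, we can assign to the vertices $v$ of $X$ distinct vertices $w_v$ of $[0,1]^{2h}$ with coordinate sum $h$. Let $\pi_v:[0,1]\to[0,1]^{2h}$ be a monotone edge path from the origin to $w_v$, traversed at constant speed.

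Realize $X$ as the set of vectors $(x_v)$ with entries in $[0,1]$, support a simplex of $X$, and largest entry $1$. Map it to a product of copies of $[0,1]^{2h}$, one for each color. The component of a given color is $\pi_v(x_v)$ if the support contains a vertex $v$ of that color, and is zero otherwise. This map is continuous. Its image is a union of products of edge paths and vertices, hence a subcomplex $K$.

The map is also injective. Some component has coordinate sum $h$. Any such component equals $w_v$ for a vertex $v$ with $x_v=1$, and so identifies $v$. The other vertices of the support are neighbors of $v$, so they are identified by the colors of the nonzero components. Their entries are then recovered from the paths. Thus $K$ is homeomorphic to $X$, and we may take $C_0=2C_1(C_1^2+1)$.
\end{proof}

\subsection{Two upper bounds}

\begin{lemma}\label{lem:primes}
Let $T$ be a primitive triangulation of $\Delta$. In any homology group of a T-hypersurface $\cH(T,\eps)$, or of a subcomplex of $T$, the order of the torsion subgroup has at most $(8d)^n$ prime divisors.
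\end{lemma}

\begin{proof}
The reflected copies of $T$ give $\RP^n$ a regular cell structure with at most $2^n\cdot d^n\cdot2^{n+1}=2(4d)^n$ simplices. The hypersurface has one cell in each simplex whose vertices carry both signs. In either case we have a regular cell complex with at most $2(4d)^n$ cells, each having at most $n+1$ facets.

Every column of a boundary matrix thus has Euclidean length at most $\sqrt{n+1}$. By Hadamard's inequality, all minors are at most $(n+1)^{(4d)^n}$ in absolute value. The order of the torsion in $H_q$ is the greatest common divisor of the nonzero minors of largest size of $\partial_{q+1}$. It therefore has at most $(4d)^n\log_2(n+1)\le(8d)^n$ prime divisors.
\end{proof}

\begin{lemma}\label{lem:algebraic}
The real loci of nonsingular real hypersurfaces of degree at most $D$ in $\RP^n$ have at most $(4D)^{3nN_D}$ isotopy types.
\end{lemma}

\begin{proof}
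Degree one gives a single type. For $e\ge2$, the singular forms of degree $e$ are the zeros of the discriminant, a real polynomial of degree $\delta=(n+1)(e-1)^n$ in the $N_e$ coefficients \cite[Ch.~13]{GKZ}. The isotopy type is constant on each component of its complement in $\RR^{N_e}$.

That complement is homeomorphic to the algebraic set $\{y\cdot\operatorname{Disc}=1\}\subset\RR^{N_e+1}$. By Milnor's theorem \cite{Mi}, a subset of $\RR^a$ defined by equations of degree at most $b$ has at most $b(2b-1)^{a-1}$ components. Degree $e$ therefore contributes at most
\[
(2\delta+2)^{N_e+1}\le(4e)^{n(N_e+1)}\le(4D)^{2nN_D}
\]
types. Now sum over $e\le D$.
\end{proof}

The same bound covers hypersurfaces whose singular points are all non-real, since a small perturbation removes those points without changing the isotopy type of the real locus.

\section{The view from the toric side}

\subsection{Line bundles on crepant resolutions}

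The skeleton also carries our examples across the mirror. Take $d=3$, and let $U$ be the affine toric variety defined by the cone over $\Delta$ in the lattice $\{x\in\ZZ^{n+1} : 3\mid\sum x_i\}$. The toric crepant resolutions $X_T\to U$ correspond to the primitive triangulations $T$ of $\Delta$, and the projective ones to the convex $T$. All are defined over $\ZZ$.

Over a field $\mathbb F$, each weight space in the cohomology of an equivariant line bundle on $X_T$ is the reduced cohomology of an induced subcomplex of $T$, shifted by one. This is \cite[Thm.~9.1.3]{CLS}, whose \v Cech proof works over any field. In particular, writing $D_a$ for the divisor of a vertex $a$,
\[
H^{q+1}\Big(X_T,\ \mathcal O\big(-\textstyle\sum_{\eps(a)=-1}D_a\big)\Big)_0\;\cong\;\widetilde H^q(L(T,\eps);\mathbb F).
\]
Call a prime $p$ \emph{special} for $X_T$ if some such weight space has different dimensions in characteristics $0$ and $p$.

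\begin{corollary}
For all large $n$, there is a prime which is special for some toric crepant resolution of $U$, but for no projective one.
\end{corollary}

\begin{proof}
A prime $p$ is special for $X_T$ exactly when some induced subcomplex of $T$ has $p$-torsion in its homology. By Theorem \ref{thm:realize} and Proposition \ref{prop:moore}, every prime below $2^{2^{cn}}$ is special for some $T$, with $c$ as in Section \ref{sec:proof}.

A convex triangulation is determined by a chamber of an arrangement of at most $N_3^{n+2}$ hyperplanes in the space $\RR^{N_3}$ of heights, one hyperplane for each minimal affine dependence. Since $N_3=O(n^3)$, there are $2^{O(n^4\log n)}$ convex triangulations. Each has at most $2^{N_3}$ induced subcomplexes, and by Lemma \ref{lem:primes} each of these contributes at most $(n+1)24^n$ primes. For large $n$ the total is smaller than the number of primes below $2^{2^{cn}}$.
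\end{proof}

\subsection{What remains}\label{sec:limits}

The hypersurfaces $\cH_S$ are explicit, and the proof shows that almost all of them are non-algebraic, but it does not name one. The constant $C$ is effective but large.

Our argument needs the number of independent local choices to exceed the number of monomials by a wide margin. It says nothing about curves and surfaces, or about quadrics. In a fixed dimension it reaches only degrees up to a double exponential in $n$. We do not know the smallest dimension in which a non-algebraic T-hypersurface exists.

\end{document}
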